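# Degree-Bounded Group Steiner Trees in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

In DEGREE-BOUNDED GROUP STEINER TREE one looks for a cheap tree that meets $k$ given groups of vertices and obeys a degree bound at each vertex. Polylogarithmic approximations were known in quasi-polynomial time, and in polynomial time only for bounded treewidth. We give the *first polynomial-time* polylogarithmic bicriteria approximation on *general undirected graphs*.

The algorithm is randomized and combinatorial. It handles any submodular covering requirement, together with a bound on the diameter. It therefore also gives the first polynomial-time polylogarithmic ratios for MIN-DEGREE STEINER $k$-TREE and undirected TELEPHONE $k$-MULTICAST. For the latter, the best polynomial-time ratio was $O(k^\epsilon)$.

We build on the approach of Hajiaghayi, Khandekar, Kortsarz and Nutov to SUBMODULAR TREE COVER, which runs a greedy recursion on a shallow tree. Their tree comes from a metric embedding, which does not control degrees. We construct a shallow tree of polynomial size that controls cost, degrees and diameter together.

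# 1 Introduction

## 1.1 DEGREE-BOUNDED GROUP STEINER TREE

Hajiaghayi asked in 2016 how well the following problem can be approximated (see [7, 11]). Throughout, graphs are undirected, $n=|V|\ge2$, costs are non-negative integers, and degree bounds are positive integers.

> DEGREE-BOUNDED GROUP STEINER TREE (DB-GST)
> *Instance:* A graph $G=(V,E)$ with edge-costs $c_e$, degree bounds $b_v$, and groups $g_1,\dots,g_k\subseteq V$, where $k\ge 2$.
> *Objective:* Find a cheapest subtree $T$ that meets every group and has $\deg_T(v)\le b_v$ for all $v$.

We assume that instances are feasible, and write $\mathrm{opt}$ for the optimum with all constraints obeyed exactly. Our approximation algorithms succeed with probability at least $1-2^{-n}$.

**Theorem 1.1** DB-GST *has a randomized polynomial-time algorithm whose output meets every group, costs $O(\log^3 n\log k)\cdot\mathrm{opt}$, and has degree $O(\log^2 n\log(nk))\cdot b_v+O(\log^5 n)$ at every vertex $v$.*

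## 1.2 DEGREE-BOUNDED SUBMODULAR TREE COVER

Theorem 1.1 follows from a result on a more general problem. It adds degree and diameter constraints to the SUBMODULAR TREE COVER problem of [14]. Diameter is measured in edges.

> DEGREE-BOUNDED SUBMODULAR TREE COVER (DB-STC)
> *Instance:* A graph $G=(V,E)$ with edge-costs $c_e$, degree bounds $b_v$, an integer $1\le D\le n$, and a value oracle for a non-decreasing submodular $f:2^V\to\mathbb Z$ with $f(\emptyset)=0$ and $F=f(V)\ge2$.
> *Objective:* Find a cheapest subtree $T$ with $f(V(T))=F$, diameter at most $D$, and $\deg_T(v)\le b_v$ for all $v$.

**Theorem 1.2** DB-STC *has a randomized algorithm, running in time polynomial in the input size and $\log F$, that finds a tree $T$ with $f(V(T))=F$ and*

- *$c(T)=O(\log^3 n\log F)\cdot\mathrm{opt}$,*
- *$\deg_T(v)=O(\log^2 n\log(nF))\cdot b_v+O(\log^5 n)$ for all $v$, and*
- *diameter $O(\log^2 n)\cdot D$.*

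A prescribed root $r$ is enforced by adding $|S\cap\{r\}|$ to $f(S)$. Taking $D=n$ gives the following special cases.

- DB-GST. Let $f(S)$ count the groups that meet $S$. This proves Theorem 1.1.

- MIN-DEGREE STEINER $k$-TREE [18, 19]. Given terminals $R\subseteq V$, we want a tree with at least $k$ terminals and the least possible maximum degree $\Delta^*$. Use zero costs and $f(S)=\min\{k,|S\cap R|\}$, and try every uniform degree bound. The best tree found has maximum degree $O(\log^3 n)\cdot\Delta^*+O(\log^5 n)$.

## 1.3 TELEPHONE $k$-MULTICAST

The diameter guarantee has the following application.

> TELEPHONE $k$-MULTICAST
> *Instance:* A graph $G=(V,E)$, a vertex $r$ holding a message, terminals $R\subseteq V$, and an integer $1\le k\le |R|$.
> *Objective:* Inform some $k$ terminals in the fewest rounds. In each round the message is passed along a matching between informed and uninformed vertices.

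**Theorem 1.3** TELEPHONE $k$-MULTICAST *has a randomized polynomial-time algorithm that finds a schedule with $O(\log^4 n)\cdot\mathrm{opt}+O(\log^6 n)$ rounds.*

## 1.4 A tree embedding that controls degrees

A *labeled tree* is a rooted tree $\mathcal T$ in which each node $t$ has a label $\lambda(t)\in V$. Labels may repeat. We say *nodes* for $\mathcal T$ and *vertices* for $G$.

Fix a *hop bound* $D'$. A simple path of $G$ is *admissible* for a non-root node $t$ if it has at most $D'$ edges and joins $\lambda(t)$ to the label of the parent of $t$. For the root, only the one-vertex path at its label is admissible.

A *realization* is a set $S$ of nodes, closed under taking parents, with an admissible path $P_t$ for each $t\in S$. For $B\subseteq E$, write

$$c(S)=\sum_{t\in S}c(P_t),\qquad \deg^B_S(v)=\sum_{t\in S}\deg_{P_t\setminus B}(v).$$

Put $h=\lceil\log_2 n\rceil+3$. Then $h\ge4$ and $n\le 2^h/8$. Our main tool is the next theorem.

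**Theorem 1.4** *There is a randomized polynomial-time algorithm that, given $G$, $c$, $r\in V$, $C>0$ and $D\ge1$, either aborts or outputs*

- *a set $B\subseteq E$ of maximum degree $O(h^5)$, and*
- *a labeled tree $\mathcal T$ with $h+3$ layers and root label $r$.*

*Fix any subtree $T^*$ of $G$ that contains $r$ and has cost at most $C$ and diameter at most $D$. With probability at least $1/2$, the algorithm does not abort and $\mathcal T$ has a realization $S^*$ with hop bound $49hD$ such that*

$$V(T^*)\subseteq\lambda(S^*),\qquad c(S^*)\le 539h^2C,\qquad \deg^B_{S^*}(v)\le5h\deg_{T^*}(v)\ \text{ for all }v\in V.$$

## 1.5 Previous work

Without degree bounds, Garg, Konjevod and Ravi [10] obtain ratio $O(\log^2 n\log k)$, when combined with the embedding of [9]. Chekuri, Even and Kortsarz [5] gave a recursive greedy algorithm. It was extended to submodular requirements by Calinescu and Zelikovsky [4] and by Hajiaghayi, Khandekar, Kortsarz and Nutov [14].

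Polylogarithmic losses are unavoidable. The cost is hard to approximate within $\log^{2-\epsilon}k$ unless NP has quasi-polynomial Las Vegas algorithms [15]. The degree is Set Cover hard even on stars [19].

For DB-GST, write $(\alpha,\beta)$ for cost ratio $\alpha$ and degree violation $\beta$. Kortsarz and Nutov [19] treated trees, and also bounded treewidth graphs without costs. Guo et al. [11] obtained $(O(\log n\log k),O(\log n))$ on trees. On general graphs, even directed ones, they obtained $(O(\log n\log k),O(\log^2n))$ in time $n^{O(\log n)}$. Dinitz, Kortsarz and Li [7] obtained $(O(\log^2n),O(\log^2n))$ in time $n^{O(w\log w)}$ for treewidth $w$. The framework of Bamas, Li and Rohwedder [2] gives polynomial-time guarantees that lose a factor $n^\epsilon$; see [17].

For MIN-DEGREE STEINER $k$-TREE, Khandekar, Kortsarz and Nutov [18] gave ratio $O(\sqrt{k\log k/\Delta^*})$. For undirected TELEPHONE $k$-MULTICAST, Hathcock, Kortsarz and Ravi [16] gave ratio $\tilde O(|R|^{1/3})$. Kamali and Seyed-Javadi [17] recently improved this to $O(k^\epsilon)$ in time $n^{O(1/\epsilon)}$ and to $O(\log^4k)$ in time $n^{O(\log k)}$, also for digraphs. Our ratio is polylogarithmic in $n$. It is better than $O(k^\epsilon)$, for every fixed $\epsilon$, once $k=(\log n)^{\omega(1)}$.

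From [14] we take the idea of valuing each recursive call by its marginal contribution to $f$, so that the loss is only linear in the height. The form of our induction follows Chekuri and Pál [6]. Exponential prices come from online routing [1]. They were combined with recursive greedy in [17], which is the closest work to Section 3. That algorithm searches the tree of *all* short vertex sequences, whose size is quasi-polynomial at logarithmic depth. Theorem 1.4 is what makes our running time polynomial.

The embedding draws on the low-degree hierarchy of Duan and Pettie [8] and on ball growing with a geometric radius [3, 20]. It raises the lengths of bottlenecks instead of deleting them, as hop-constrained expander decompositions do [13]. Embeddings with several copies of a vertex appear in [12], without degree guarantees.

## 1.6 Organization

Section 2 constructs the embedding. Section 3 gives the greedy algorithm and proves Theorem 1.2. Section 4 treats multicast.

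# 2 Constructing the embedding (Theorem 1.4)

## 2.1 Preliminaries and notation

For a *scale* $j\in\{0,\dots,h\}$, let $C_j=4C/2^j$. The construction maintains positive vertex weights $\omega$. At scale $j$, the *length* of a path $P$ is

$$\frac{c(P)}{C_j}+\frac{|E(P)|}{D}+\omega(V(P)).$$

Let $d(u,v)$ be the least length of a $uv$-path under the current weights and scale. In particular $d(v,v)=\omega(v)$. Let $d(v,X)=\min_{x\in X}d(v,x)$. The function $d$ is symmetric and obeys the triangle inequality. Set

$$\varepsilon=\frac1{384h^2(h+1)}.$$

## 2.2 Intuition

- We cut $T^*$ recursively into pieces, to depth $h$. Guessing one vertex of every piece along a root-to-leaf chain would take $n^{\Theta(h)}$ guesses.

- Instead, all vertices of a piece will share a precomputed *hub*. A *backbone* $B$ joins the pieces to their hubs. Weights grow along the paths added to $B$, which keeps its degrees small.

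- A piece may become too heavy to be served by the backbone. Sampling vertices by weight hits every such piece, and we repeat the construction on the sample. The expected sample size roughly halves each time.

- A piece is described by the last sample that hits it, and by the number of failed attempts before it gets a common hub. Along a chain, the first numbers are monotone and the second sum to $O(h)$. So there are only $2^{O(h)}$ descriptions.

## 2.3 The algorithm

The algorithm appears in Figure 1. The weights $\omega$ and the set $B$ are global. Each call to `Carve` starts with no hubs assigned. It returns a partial map from $V$ to $A$ that is defined on all of $A$.

> Procedure `Carve`$(A,j)$:
>
> **While** some $z\in A$ has no hub, start a *cluster* with $X\leftarrow\{z\}$, and repeat the following *round* until the coin shows heads.
>
> 1. **Route:** Set $Y\leftarrow X$. While some $a\in A\setminus Y$ has no hub and has $d(a,X)\le6$: take a shortest path $P$ from $a$ to $X$, add its edges to $B$, multiply $\omega(v)$ by $1+\varepsilon$ for all $v\in V(P)$, and add $a$ to $Y$.
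> 2. **Assign:** Give hub $z$ to every $v\in V$ that has no hub and satisfies $v\in X$ or $d(v,X)\le3$.
> 3. **Grow:** Set $X\leftarrow Y$ and toss a fair coin.
>
> Algorithm `Embed`:
>
> Set $B\leftarrow\emptyset$ and $A_0\leftarrow V$. **For** each *level* $q=0,\dots,h$:
>
> 1. Reset $\omega(v)\leftarrow1/(64hn)$ for all $v$.
> 2. For $j=0,\dots,h$ and $g=0,\dots,8h-1$, let $\mathrm{hub}_{q,j,g}\leftarrow$ `Carve`$(A_q,j)$.
> 3. Let $\omega_q$ be the current weights. Put each $v\in V$ in $A_{q+1}$ independently with probability $\min\{1,2h\,\omega_q(v)\}$.

Figure 1: Computing the backbone and the hubs.

We abort if a cluster would take more than $4h$ rounds. For the probability estimates we let the process continue regardless, and bound the probability of aborting separately.

A *pattern* is a sequence $(q_0,g_0),\dots,(q_h,g_h)$ of pairs of non-negative integers with

$$h\ge q_0\ge\dots\ge q_h,\qquad \sum_j g_j<8h.$$

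For every vertex $v$ and every pattern, form the word

$$\big(r,\ \mathrm{hub}_{q_0,0,g_0}(v),\ \dots,\ \mathrm{hub}_{q_h,h,g_h}(v),\ v\big),$$

provided all these hubs are defined. The nodes of $\mathcal T$ are the non-empty prefixes of these words. The label of a node is its last letter, and deleting that letter gives its parent.

There are $\binom{2h+1}{h+1}\le4^h$ sequences $(q_j)$ and $\binom{9h}{h+1}\le2^{9h}$ sequences $(g_j)$. Hence $\mathcal T$ has $n^{O(1)}$ nodes and $h+3$ layers, and the algorithm takes polynomial time.

## 2.4 Properties of the backbone

**Lemma 2.1** *The maximum degree of $B$ is $O(h^5)$.*

*Proof:* A routed path has length at most 6, so it contains $v$ only if $\omega(v)\le6$ at that time. Within one level, $v$ therefore lies on at most $1+\log_{1+\varepsilon}(384hn)=O(h^4)$ routed paths. Each adds at most 2 to its degree, and there are $h+1$ levels. ∎

**Lemma 2.2** *If the algorithm does not abort, then after a call* `Carve`$(A,j)$ *each $a\in A$ is joined to its hub by a walk in $B$ with at most $24hD$ edges and cost at most $24hC_j$.*

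*Proof:* By induction, after the Route step of round $i$ of a cluster, every vertex of $Y$ is joined to $z$ by at most $i$ routed paths. Each has at most $6D$ edges and cost at most $6C_j$, and $i\le4h$. If $a\in A$ receives its hub in this round, then $a\in X$ or $d(a,X)\le3$. In both cases $a\in Y$, since the Route step has terminated. ∎

**Lemma 2.3** $\Pr[A_{h+1}\ne\emptyset]\le1/8$.

*Proof:* Consider one call and one $a\in A$. Each time $a$ is routed, the next coin shows tails with probability $1/2$. In that case $a$ lies in $X$ in the next round, has a hub by the end of that round, and is never routed again in this call. So the call routes at most $2|A|$ paths in expectation, whatever happened before it.

Each routed path raises $\omega(V)$ by at most $6\varepsilon$, and a level has $8h(h+1)$ calls. Thus

$$\mathbb E|A_{q+1}|\le2h\Big(\frac1{64h}+96h(h+1)\,\varepsilon\,\mathbb E|A_q|\Big)=\frac1{32}+\frac12\,\mathbb E|A_q|.$$

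It follows that $\mathbb E|A_{h+1}|\le n/2^{h+1}+1/16\le1/8$. ∎

Let $K$ be a subtree of $G$. A call `Carve`$(A,j)$ *splits* $K$ if all of the following hold:

- $K$ contains a vertex of $A$;
- $\omega(V(K))\le1$ at the end of the call;
- no vertex is the hub of all vertices of $K$.

**Lemma 2.4** *Fix $K$ with cost at most $C_j$ and diameter at most $D$. Conditioned on any history before it, a call at scale $j$ splits $K$ with probability at most $1/2$.*

*Proof:* We may assume that there is some $a\in A\cap V(K)$. Since $a$ eventually gets a hub, there is a first round in which some $v\in V(K)$ gets a hub, say $z$. This round is identified before its coin is tossed. It suffices to show that $K$ is not split if that coin shows tails.

Suppose that it shows tails, and that $\omega(V(K))\le1$ at the end of the call. Weights only grow during the call. So throughout the call $d(u,u')\le3$ for all $u,u'\in V(K)$, including $u=u'$.

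When $v$ gets its hub we have $d(v,X)\le3$, and so $d(a,X)\le6$. The vertex $a$ had no hub when the preceding Route step ended. Hence $a\in Y$. In the next round $a\in X$, and the Assign step gives hub $z$ to all remaining vertices of $K$. ∎

## 2.5 Decomposing the tree $T^*$

Take a depth-first tour of $T^*$ from $r$, which traverses every edge twice. Let $v_1=r,v_2,\dots$ be the vertices in order of first visit. Let $\tau_i\le2C$ be the cost of the tour up to the first visit of $v_i$. Place $v_i$ at the point

$$x_i=\frac{\tau_i}{4C}+\frac{i-1}{2n}\in[0,1).$$

For $0\le j\le h$, a *block of depth $j$* is a non-empty set of the form $\{v_i: s2^{-j}\le x_i<(s+1)2^{-j}\}$ with $s$ an integer. Blocks of different depths are regarded as distinct. They form a tree in which every block has at most two children. There are at most $\min\{2^j,n\}$ blocks of depth $j$. Since $x_{i+1}-x_i\ge1/(2n)>2^{-h}$, blocks of depth $h$ are singletons.

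The vertices of a block $I$ are consecutive, say $v_i,\dots,v_{i'}$. Let $K_I$ be the subtree traced by the tour between the first visits of $v_i$ and $v_{i'}$.

**Claim 2.5** *Let $I$ have depth $j$. Then $K_I$ contains $I$, has cost at most $C_j$, and has diameter at most $D$. If $I'$ is a child of $I$, then $K_{I'}\subseteq K_I$. Each edge lies in $K_I$ for at most two blocks $I$ of any one depth.*

*Proof:* The cost is at most $\tau_{i'}-\tau_i\le4C(x_{i'}-x_i)\le C_j$. The diameter bound is inherited from $T^*$. The tour segment of a child lies inside that of its parent. Segments of distinct blocks of one depth share no step of the tour. ∎

Let $g(I,q)$ be the number of consecutive calls, starting from $g=0$, that split $K_I$ at level $q$ and at scale equal to the depth of $I$. The *chain* of $v\in V(T^*)$ is the sequence $I_0,\dots,I_h$ of blocks containing $v$.

**Lemma 2.6** *With probability at least $1/2$, all of the following hold.*

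(i) *The algorithm does not abort.*

(ii) *$A_{h+1}=\emptyset$.*

(iii) *For every block $I$ and level $q$, if $\omega_q(V(K_I))>1$ then $K_I$ meets $A_{q+1}$.*

(iv) *For every chain $I_0,\dots,I_h$ and all $h\ge q_0\ge\dots\ge q_h\ge0$, we have $\sum_j g(I_j,q_j)<8h$.*

*Proof:* We show that each item fails with probability at most $1/8$.

For (i), there are at most $8h(h+1)^2n$ clusters, and each exceeds $4h$ rounds with probability $2^{-4h}$. The union bound gives at most $h(h+1)^2/8^h\le1/8$. Item (ii) is Lemma 2.3.

For (iii), condition on $\omega_q$. The sample misses a given set of weight greater than 1 with probability at most $e^{-2h}$. There are at most $n(h+1)^2$ pairs $(I,q)$, and $n(h+1)^2e^{-2h}\le1/8$.

If (iv) fails, then for some chain and some sequence $(q_j)$ there are integers $m_j\ge0$ with $\sum_j m_j=8h$ and $g(I_j,q_j)\ge m_j$ for all $j$. Fix the chain and both sequences. The event then says that $8h$ specified distinct calls each split a specified subtree. Applying Lemma 2.4 to these calls in the order of execution bounds its probability by $2^{-8h}$.

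There are at most $n$ chains, at most $4^h$ sequences $(q_j)$, and $\binom{9h}{h}\le(9e)^h\le2^{5h}$ sequences $(m_j)$. So (iv) fails with probability at most $n2^{-h}\le1/8$. ∎

## 2.6 Building the realization

Assume (i)–(iv). For a block $I$ of depth $j$, let $q(I)$ be the largest $q\le h$ such that $K_I$ meets $A_q$. Choose $a(I)\in A_{q(I)}\cap V(K_I)$, and put $g(I)=g(I,q(I))$.

The subtrees $K_I$ are nested along a chain, so $q(I)$ is non-increasing along it. By (iv), the pairs $(q(I),g(I))$ along any chain form a pattern. In particular $g(I)<8h$. So the call with indices $(q(I),j,g(I))$ exists, and it does not split $K_I$.

By the maximality of $q(I)$ and by (ii), $K_I$ misses $A_{q(I)+1}$. By (iii), its weight is at most 1 throughout level $q(I)$. Thus the first two conditions for splitting hold in this call, and the third must fail. So all vertices of $K_I$ receive a common hub $z(I)$. Let $W(I)$ be the walk in $B$ between $a(I)$ and $z(I)$ given by Lemma 2.2.

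It follows that for each $v\in V(T^*)$, with chain $I_0,\dots,I_h$, the word $(r,z(I_0),\dots,z(I_h),v)$ is a leaf of $\mathcal T$. Let $S^*$ consist of these leaves and their ancestors. Then $V(T^*)\subseteq\lambda(S^*)$. We use three kinds of *routes*.

1. For the block $I$ of depth 0, go from $r$ to $a(I)$ in $K_I$, and then along $W(I)$ to $z(I)$.
2. For a block $I$ with child $I'$, go from $z(I)$ along $W(I)$ to $a(I)$, then to $a(I')$ in $K_I$, and then along $W(I')$ to $z(I')$.
3. For a block $I=\{v\}$ of depth $h$, go from $z(I)$ along $W(I)$ to $a(I)=v$.

Each route belongs to exactly one non-root node of $S^*$, and each such node has at least one route. Keep one route per node and shorten it to a simple path.

If $I$ has depth $j$ in the list above, then the route has at most $49hD$ edges and costs at most $49hC_j$. At most $2^{j+1}$ routes of the last two kinds have $I$ of depth $j$. Therefore

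$$c(S^*)\le49h\Big(C_0+\sum_{j=0}^h2^{j+1}C_j\Big)=49h(8h+12)C\le539h^2C.$$

An edge outside $B$ can occur only in the part of a route that lies in $K_I\subseteq T^*$. By Claim 2.5, it occurs in at most four routes of the second kind for each depth $j<h$. So it occurs in at most $4h+1\le5h$ routes altogether. Hence $\deg^B_{S^*}(v)\le5h\deg_{T^*}(v)$, which completes the proof of Theorem 1.4. ∎

# 3 Approximating DB-STC (Theorem 1.2)

## 3.1 Preliminaries and notation

Fix a labeled tree $\mathcal T$ with $L$ layers, a hop bound $D'$, a set $B\subseteq E$, a budget $C'>0$, and capacities $u_v\ge2$. The *load* of a simple path $P$ on $v$ is

$$\ell_v(P)=\deg_{P\setminus B}(v)/u_v\le1.$$

Loads of collections of paths are added with multiplicity.

**Lemma 3.1** *Suppose some realization $S^*$ has $f(\lambda(S^*))=F$, cost at most $C'$, and load at most 1 on every vertex. Then we can find realizations whose labels together have $f$-value $F$, whose total cost is at most $8L(1+\ln F)C'$, and whose total load on each vertex is at most $2L\log_2(e^4nF^4)$. The algorithm is deterministic, and is polynomial in $|\mathcal T|$, the input size and $\log F$.*

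The *state* of the algorithm is a pair $(U,w)$. Here $U$ is the set of labels collected so far, and $w$ is a vector of vertex weights, unrelated to $\omega$. Initially $U=\emptyset$ and $w\equiv1$. For a set $S$ of nodes, write $f_U(S)=f(U\cup\lambda(S))-f(U)$.

The algorithm works in phases. Each phase fixes two numbers $\gamma,\eta>0$ and uses

$$\mathrm{price}_w(P)=\gamma\,c(P)+\eta\sum_v w_v\,\ell_v(P).$$

This price is a sum of non-negative terms over the edges of $P$. So an admissible path of least price can be found by the Bellman–Ford algorithm.

To *buy* $P$ is to pay its current price and multiply each $w_v$ by $1+\ell_v(P)/(2L)$. If purchases with total payment $p$ change $w$ to $w'$, then

$$\eta\,\big(w'(V)-w(V)\big)\le\frac p{2L}.\tag{1}$$

Consequently, every collection $Q$ of paths with all loads at most 1 satisfies

$$\mathrm{price}_{w'}(Q)\le\mathrm{price}_w(Q)+\frac p{2L}.\tag{2}$$

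## 3.2 The greedy algorithm

The *rank* of a node is $L$ minus its depth, so ranks lie between 1 and $L$. Let $\beta_i=1-i/(2L)$. Let $\mathrm{pay}(S)$ be the sum of the prices of the paths of $S$ at the times they were bought. The procedure in Figure 2 visits each node at most once.

> Algorithm `Collect`$(t)$, for $t$ of rank $i$:
>
> 1. **Initialize:** Save the state as $(U_0,w_0)$. If $t$ has no admissible path, **return** $\emptyset$.
> 2. **Buy** an admissible path $P_t$ of least price. Add $\lambda(t)$ to $U$ and set $S\leftarrow\{t\}$.
> 3. **Recurse:** For each child $t'$ of $t$ in turn, set $S\leftarrow S\,\cup$ `Collect`$(t')$.
> 4. **Test:** If $i\,f_{U_0}(S)\ge\beta_i\,\mathrm{pay}(S)$, **return** $S$ with its paths. Otherwise restore the state $(U_0,w_0)$ and **return** $\emptyset$.

Figure 2: The greedy recursion.

Rejected purchases are undone. So the net effect of a call on the state is exactly that of buying the paths it returns and collecting their labels.

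A *candidate at $t$* is either empty, or a subtree of $\mathcal T$ with top node $t$ together with an admissible path for each of its nodes. We also require a candidate to have load at most 1 on every vertex.

**Lemma 3.2** *Let $t$ have rank $i$, and suppose* `Collect`$(t)$ *starts in state $(U,w)$ and returns $S$. Then every candidate $Q$ at $t$ satisfies*

$$i\,f_U(S)-\beta_i\,\mathrm{pay}(S)\ \ge\ f_U(Q)-\mathrm{price}_w(Q).$$

*Proof:* We use induction on $i$. The left side is non-negative by Step 4, so assume $Q\ne\emptyset$. Then $t$ has an admissible path.

Let $\hat S$ and $(\hat U,\hat w)$ be the set and the state after Step 3. Step 4 returns whichever of $\hat S$ and $\emptyset$ makes the left side larger. So it suffices to prove the inequality for $\hat S$.

Let $t_1,\dots,t_m$ be the children of $t$. The case $m=0$, in which the sums below are empty, covers the base of the induction. Suppose the call on $t_s$ starts in state $(U_s,w_s)$ and returns $S_s$. Let $Q_s$ be the part of $Q$ at or below $t_s$, which is a candidate at $t_s$.

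We have $U_s\subseteq\hat U$ and $w_s\le\hat w$. The induction hypothesis and submodularity therefore give

$$(i-1)f_{U_s}(S_s)-\beta_{i-1}\,\mathrm{pay}(S_s)\ \ge\ f_{\hat U}(Q_s)-\mathrm{price}_{\hat w}(Q_s).\tag{3}$$

We sum (3) over $s$ and use four facts.

- The marginal gains telescope, so $\sum_s f_{U_s}(S_s)\le f_U(\hat S)$.
- Since $\lambda(t)\in\hat U$, submodularity and monotonicity give $\sum_s f_{\hat U}(Q_s)\ge f_{\hat U}(Q)\ge f_U(Q)-f_U(\hat S)$.
- Applying (2) to the union of the $Q_s$ gives $\sum_s\mathrm{price}_{\hat w}(Q_s)\le\sum_s\mathrm{price}_w(Q_s)+\mathrm{pay}(\hat S)/(2L)$.
- If $P^*$ is the path of $Q$ at $t$, then $\beta_{i-1}\,\mathrm{price}_w(P_t)\le\mathrm{price}_w(P^*)$, by Step 2.

Since $\mathrm{pay}(\hat S)=\mathrm{price}_w(P_t)+\sum_s\mathrm{pay}(S_s)$, we obtain

$$(i-1)f_U(\hat S)-\beta_{i-1}\,\mathrm{pay}(\hat S)\ \ge\ f_U(Q)-f_U(\hat S)-\mathrm{price}_w(Q)-\frac{\mathrm{pay}(\hat S)}{2L}.$$

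As $\beta_i=\beta_{i-1}-1/(2L)$, this is the required inequality. ∎

## 3.3 Proof of Lemma 3.1

While $\rho=F-f(U)$ is positive, run a phase. It sets

$$\gamma=\frac{\rho}{4C'},\qquad\eta=\frac{\rho}{4w(V)},$$

and calls `Collect` on the root. The state carries over from one phase to the next.

Let $S$ be the output of a phase, and let $\delta$ be the resulting increase in $f(U)$. At the start of the phase, $f_U(S^*)=\rho$ and $\mathrm{price}_w(S^*)\le\rho/4+\rho/4$. Lemma 3.2 gives

$$L\delta-\tfrac12\,\mathrm{pay}(S)\ \ge\ \tfrac12\,\rho.\tag{4}$$

The rest of the proof uses $S^*$ only through (4).

First, $\delta\ge\rho/(2L)$. Since $f$ is integral, there are $O(L\log F)$ phases. Also $\delta/\rho\le\sum_{x=\rho-\delta+1}^{\rho}1/x$, so the ratios $\delta/\rho$ sum to at most $1+\ln F$ over all phases.

Second, $\mathrm{pay}(S)\le2L\delta$. Hence $c(S)\le\mathrm{pay}(S)/\gamma\le8LC'\delta/\rho$. Summing over the phases gives the cost bound.

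Third, by (1) the phase raises $w(V)$ by at most $\delta/\eta$, that is, by a factor of at most $1+4\delta/\rho$. So at the end $w(V)\le ne^{4(1+\ln F)}=e^4nF^4$. Let $y_v$ be the total load on $v$. Since $1+x\ge2^x$ on $[0,1]$, we have $w_v\ge2^{y_v/(2L)}$. Therefore $y_v\le2L\log_2(e^4nF^4)$.

Each phase makes $O(|\mathcal T|)$ oracle calls and shortest-path computations. Each weight is a product of polynomially many rationals of polynomial size. So the running time is polynomial. ∎

## 3.4 Putting things together

Try every $r\in V$ and every $C\in\{1/2,1,2,4,\dots\}$, up to the first value that is at least $c(E)$. For each choice, delete the edges of cost greater than $C$ and make $n$ independent trials.

A trial applies Theorem 1.4, and then runs the algorithm of Lemma 3.1 with

$$L=h+3,\qquad D'=49hD,\qquad C'=539h^2C,\qquad u_v=5hb_v.$$

We discard the trial if the embedding aborts, or as soon as a phase violates (4). Thus every trial takes polynomial time, and every surviving trial satisfies the bounds of Lemma 3.1.

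In a surviving trial, let $H$ be the union of the paths found. It is connected, and all its vertices are within $(L-1)D'$ edges of $r$ in $H$. Let $T$ be a breadth-first spanning tree of $H$ from $r$. Then $f(V(T))=F$, the diameter of $T$ is $O(h^2)D$, and $c(T)=O(h^3\log F)\,C$. Moreover,

$$\deg_T(v)\le\deg_B(v)+u_v\cdot2L\log_2(e^4nF^4)=O(h^5)+O(h^2\log(nF))\,b_v.$$

We output the cheapest tree over all surviving trials.

Let $T^*$ be optimal. Consider any $r\in V(T^*)$ and the least tried value $C\ge\mathrm{opt}$. No edge of $T^*$ is deleted. By Theorem 1.4, each trial for this choice satisfies the hypothesis of Lemma 3.1 with probability at least $1/2$. So one of them survives with probability at least $1-2^{-n}$.

If $\mathrm{opt}\ge1$, then $C\le2\,\mathrm{opt}$. If $\mathrm{opt}=0$, then $C=1/2$ and all remaining edges have cost zero. The cost bound holds in both cases, and Theorem 1.2 follows. ∎

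# 4 Approximating TELEPHONE $k$-MULTICAST (Theorem 1.3)

We use Ravi's connection [21] between schedules and trees of small degree and diameter.

Assume $\mathrm{opt}\ge1$. The calls of an optimal schedule form a tree that contains $r$ and at least $k$ terminals. Its depth and its maximum degree are at most $\mathrm{opt}\le n$.

For each $\theta\in\{1,\dots,n\}$, apply Theorem 1.2 with zero costs and

$$b_v=\theta,\qquad D=\min\{2\theta,n\},\qquad f(S)=\min\{k,|S\cap R|\}+|S\cap\{r\}|.$$

For $\theta=\mathrm{opt}$ we obtain a tree containing $r$ and at least $k$ terminals. Its depth from $r$ is $O(\log^2n)\cdot\mathrm{opt}$, and its maximum degree is $\Delta=O(\log^3n)\cdot\mathrm{opt}+O(\log^5n)$.

Let every informed vertex call its children in order of non-increasing subtree size. The first child is informed one round after its parent, and any other child at most $\Delta$ rounds after its parent. The subtree of a child other than the first has at most half the size of its parent's subtree. So a path from $r$ contains at most $\log_2n$ such children.

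The schedule therefore ends within

$$O(\log^2n)\cdot\mathrm{opt}+\Delta\log_2n=O(\log^4n)\cdot\mathrm{opt}+O(\log^6n)$$

rounds. We return the shortest schedule over all $\theta$. ∎

# 5 Conclusions

Degree and diameter bounds can be added to submodular tree cover on any undirected graph, in polynomial time and with polylogarithmic losses. We have not optimized the exponents in the ratios or in the running time. It is open whether the ratios that [11] achieves in quasi-polynomial time can be matched in polynomial time, and whether $\log n$ can be replaced by $\log k$ throughout.

The embedding needs the graph to be undirected. Lemma 2.4 uses the symmetry of distances, and the routes traverse the walks $W(I)$ in both directions. Our results do not extend to directed multicast by this method.
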